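\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bfC}{\mathbb{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Degeneration of geodesics]{Generic Degeneration of Geodesics\\ in the Space of K\"ahler Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every compact K\"ahler manifold the weak geodesic between two generic smooth K\"ahler metrics is not uniformly positive. This happens for a set of endpoints which is open and dense for the Mabuchi distance. For a dense set of endpoints, the form at every interior time even vanishes on an open set. On an arbitrary compact Hermitian manifold we show that Donaldson's conjecture on smooth geodesics fails for a set of endpoints which is open and dense in the uniform topology.
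\end{abstract}

\maketitle

\section{Introduction}

The homogeneous complex Monge-Amp\`ere ({\em HCMA}) equation is the geodesic equation for the Riemannian structure which Mabuchi~\cite{Ma}, Semmes~\cite{Se} and Donaldson~\cite{Do} put on the space of K\"ahler metrics in a fixed class. Donaldson conjectured that any two points of this space are joined by a smooth geodesic. Chen~\cite{Ch} constructed weak geodesics, and Guan and Li~\cite{GL} extended the construction to Hermitian manifolds in order to study the conjecture in that setting.

In the K\"ahler case weak geodesics are $C^{1,1}$, by Chu, Tosatti and Weinkove~\cite{CTW}. The examples of Lempert and Vivas~\cite{LV} and Darvas and Lempert~\cite{DL} show that they need not be $C^2$. Darvas~\cite{Da14} found counterexamples to the conjecture on every K\"ahler manifold and, except on $\mathbb{CP}^1$, a $C^\infty$ open set of them.

Two weaker forms of the conjecture survive these examples. The first asks whether a weak geodesic is at least a path of uniformly positive metrics with bounded coefficients. Hu~\cite{Hu} proved this when the endpoints are close in $C^2$. Ross and Witt Nystr\"om~\cite{RW15}, \cite{RW19} found degenerate solutions of the HCMA equation on the product of $\mathbb{CP}^1$ with a disc, but to our knowledge the question for geodesic segments has remained open. The second asks whether the conjecture holds approximately, that is, whether the pairs joined by smooth geodesics are dense for the Mabuchi distance. We shall show that both answers are negative on every K\"ahler manifold, and that degeneration is in fact the generic behavior.

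Let $(M^n,\omega)$, $n\geq1$, be a compact connected Hermitian manifold. We write $dd^c=\frac{\sqrt{-1}}{2}\partial\bar\partial$ and
\[ \cH=\{\phi\in C^\infty(M):\ \omega_\phi:=\omega+dd^c\phi>0\}. \]
A {\em classical geodesic} is a function $\varphi=\varphi_t(z)\in C^2(M\times[0,1])$ with $\omega_{\varphi_t}>0$ for all $t$ and
\begin{equation}\label{geo}
\ddot\varphi=g(\varphi)^{j\bar k}\dot\varphi_j\dot\varphi_{\bar k},
\end{equation}
where $g(\varphi)$ is the metric of $\omega_{\varphi_t}$. As in \cite{GL}, we use \eqref{geo} also when $\omega$ is not closed.

Suppose first that $\omega$ is K\"ahler. We call the weak geodesic joining $\varphi_0,\varphi_1\in\cH$ {\em nondegenerate} if there is $c_0>0$ such that
\[ \omega_{\varphi_t}\geq c_0\,\omega\quad\mbox{for all } t\in[0,1], \]
and {\em degenerate} otherwise. Let $d_p$ be the length metric on $\cH$ defined by the norms $(\int_M|\dot\varphi|^p\omega_\varphi^n)^{1/p}$, so that $d_2$ is the Mabuchi distance. Our main result is the following.

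\begin{theorem}\label{th1}
Let $(M,\omega)$ be a compact K\"ahler manifold. There is a set $\cU\subset\cH\times\cH$, open for $d_1$ and dense in the $C^{1,\alpha}$ norm for every $\alpha<1$, such that the weak geodesic joining any pair in $\cU$ is degenerate.
\end{theorem}

Since $d_1\leq Cd_2\leq C'\|\cdot\|_{C^0}$, the set $\cU$ is open and dense both for the Mabuchi distance and in the uniform topology. Thus the pairs joined by smooth geodesics are nowhere dense. By Hu's theorem, density in $C^{1,\alpha}$ cannot be improved to density in $C^2$.

Theorem~\ref{th1} does not say how large the set of degeneracy is. It can have interior points at all times.

\begin{theorem}\label{th2}
Let $(M,\omega)$ be a compact K\"ahler manifold. There is a set of pairs in $\cH\times\cH$, dense in $C^{1,\alpha}$ for every $\alpha<1$, whose weak geodesics have the following property: for each $t\in(0,1)$ the form $\omega_{\varphi_t}$ vanishes identically on a nonempty open subset of $M$.
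\end{theorem}

Both proofs use $d\omega=0$, and we do not know whether these theorems hold in the presence of torsion. The generic failure of Donaldson's conjecture, however, needs no assumption on $\omega$.

\begin{theorem}\label{th3}
Let $(M,\omega)$ be a compact Hermitian manifold. There is a subset of $\cH\times\cH$, open in $C^0$ and dense in $C^{1,\alpha}$ for every $\alpha<1$, no pair in which is joined by a classical geodesic.
\end{theorem}

To prove Theorem~\ref{th1} we dig several small logarithmic wells in one endpoint. The level sets of $\dot\varphi$ then follow curves of the form $z^2=1+e^w$, which are branched over the time variable $w$. The function $\log|dz/dw|$ has slope $1$ in $\mathrm{Re}\,w$ before the branching and slope $\frac12$ after it, whereas along a smooth geodesic it would be subharmonic. The main difficulty is to recover this subharmonicity for a nondegenerate weak geodesic, in a form which is independent of $c_0$ and passes to $d_1$ limits. The merging of wells is akin to the changes of topology in the Hele-Shaw flow used in \cite{RW15}.

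In Section~\ref{P} we collect known facts and fix a normalization. The wells are constructed in Section~\ref{B}. Section~\ref{N} contains the estimates for nondegenerate geodesics. Theorems~\ref{th1}, \ref{th2} and \ref{th3} are proved in Sections~\ref{G}, \ref{V} and \ref{H}, respectively.

\section{Preliminaries}\label{P}

We regard a path $\varphi$ as a function of $(z,w)$, where $w=t+\sqrt{-1}s$, which is independent of $s$. A classical geodesic satisfies
\begin{equation}\label{hcma}
\omega+dd^c\varphi\geq0,\qquad(\omega+dd^c\varphi)^{n+1}=0
\end{equation}
in the variables $(z,w)$, where $\omega$ is pulled back from $M$. In particular $\varphi$ is convex in $t$.

Let $\omega$ be K\"ahler. For $\varphi_0,\varphi_1\in\cH$, equation~\eqref{hcma} has a unique solution with these boundary values and with bounded $dd^c\varphi$; see \cite{Ch}, \cite{Bl}. This is the {\em weak geodesic}. It belongs to $C^1(M\times[0,1])$ and to $W^{2,p}_{loc}$ for all $p<\infty$. It lies above every continuous $\omega$-plurisubharmonic function of $(z,w)$, independent of $s$, whose boundary values are at most $\varphi_0$ and $\varphi_1$.

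The energy of bounded $\omega$-plurisubharmonic functions is defined up to a constant by
\begin{equation}\label{energy}
E(v)-E(u)=\frac1{n+1}\sum_{k=0}^n\int_M(v-u)\,\omega_u^k\wedge\omega_v^{n-k}.
\end{equation}
We shall use the following facts, for which we refer to \cite{Da15}. The energy is affine along weak geodesics. The metric $d_1$ extends to bounded $\omega$-plurisubharmonic functions, and $d_1(u,v)=E(v)-E(u)$ when $u\leq v$. If $d_1(u_j,u)\to0$, then $u_j\to u$ in $L^1$, $E(u_j)\to E(u)$, and $\omega_{u_j}^n\to\omega_u^n$ weakly.

\begin{lemma}\label{comp}
Let $\varphi$ be a weak geodesic on a K\"ahler manifold and $Q$ a continuous $\omega$-plurisubharmonic function on $M$, or let $\varphi$ be a classical geodesic on a Hermitian manifold and $Q\in\cH$. If $Q\leq\varphi_0$ and $Q+\tau\leq\varphi_1$ for a constant $\tau$, then $Q+t\tau\leq\varphi_t$.
\end{lemma}

\begin{proof}
The first case was recalled above. If the second failed, then for small $\eta>0$ the function $Q+t\tau+\eta(t^2-t)-\varphi$ would have an interior maximum. There $\omega+dd^c\varphi\geq\omega_Q+\eta\,dd^ct^2>0$, contrary to \eqref{hcma}.
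\end{proof}

In each theorem we have to perturb an arbitrary pair $(\psi_0,\psi_1)\in\cH\times\cH$. Adding a constant to one endpoint changes a geodesic by an affine function of $t$. We may therefore assume that
\[ \psi_1\leq\psi_0\ \mbox{ on $M$, with equality at a point $p$.} \]
Choose coordinates $z$ centered at $p$ and a constant $A$ such that near $p$, with $\beta=dd^c|z|^2$,
\begin{equation}\label{n1}
2\beta\leq\omega_{\psi_i}\leq A\beta\quad(i=0,1),\qquad 0\leq\psi_0-\psi_1\leq A|z|^2.
\end{equation}
In the K\"ahler case we also choose a local potential $\rho$ with
\begin{equation}\label{n2}
dd^c\rho=\omega_{\psi_1},\qquad|z|^2\leq\rho\leq A|z|^2,\qquad|\nabla^2\rho|\leq A.
\end{equation}
Fix a Hermitian metric $\gamma\leq\omega_{\psi_1}$ on $M$ which equals $\beta$ near $p$. Lengths of tangent vectors will be measured with $\gamma$.

We now take $z/\delta$ as new coordinates, and multiply $\omega$, $\gamma$ and all potentials by $\delta^{-2}$. This takes geodesics to geodesics. For small $\delta$, the relations \eqref{n1}, \eqref{n2} and $\gamma=\beta$ hold with the same $A$ on as large a coordinate ball as we wish. Moreover,
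\begin{equation}\label{curv}
dd^c\log|v|^2\geq-\gamma
\end{equation}
on the complement of the zero section in $T^{1,0}M$, because the left side is unchanged by the scaling.

We work in the new units from now on. A perturbation supported in a fixed ball and bounded in $C^2$, independently of $\delta$, has $C^{1,\alpha}$ norm $O(\delta^{1-\alpha})$ in the original units. This gives the density in all three theorems. The letter $C$ denotes constants which depend only on $n$ and $A$.

\section{Barrier estimates}\label{B}

For small $r>0$ and $0<\varepsilon<r^4$ let
\[ G(z)=(z_1^2-r^2,\dots,z_n^2-r^2),\qquad q=|G|^2. \]
We call the $2^n$ zeros $(\pm r,\dots,\pm r)$ of $G$ the {\em wells}. Note that
\begin{equation}\label{qsize}
n^{-1/2}|z|^2-\sqrt n\,r^2\leq\sqrt q\leq|z|^2+\sqrt n\,r^2 .
\end{equation}
Fix a cutoff function $0\leq\zeta\leq1$ supported in $\{|z|\leq\frac34\}$ and equal to $1$ on $\{|z|\leq\frac12\}$. Set
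\[ g=c\,\zeta\log(q+\varepsilon),\qquad L=c\log(1/\varepsilon). \]
For small $r$ we have $q+\varepsilon\leq1$ on the support of $\zeta$, and $q\geq1/(64n)$ for $|z|\geq\frac12$. Hence we can fix $c=c(n)\in(0,1)$ such that
\[ dd^cg\geq-\beta,\qquad-L\leq g\leq0 \]
for all small $r$ and $\varepsilon$. By \eqref{n1}, both $\psi_0+g$ and $\psi_1+g$ belong to $\cH$. Define
\[ k=c\log\min\{1,\max\{q,\varepsilon\}\},\qquad\theta=1+\frac kL\in[0,1], \]
with $k=0$ outside the coordinate ball. Then $|g-k|\leq C$ on $M$.

\begin{lemma}\label{loc}
Let $\varphi$ be a weak geodesic on a K\"ahler manifold or a classical geodesic on a Hermitian manifold. Suppose that
\begin{equation}\label{near}
|\varphi_0-\psi_0-g|<1,\qquad|\varphi_1-\psi_1|<1\quad\mbox{on $M$.}
\end{equation}
Then at every point of $M$,
\[ \dot\varphi_t\geq L-\frac C{t-\theta}\ \mbox{ if } t>\theta,\qquad
   \dot\varphi_t\leq\frac C{\theta-t}\ \mbox{ if } t<\theta. \]
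\end{lemma}

\begin{proof}
Apply Lemma~\ref{comp} with $(Q,\tau)=(\psi_1+g-1,0)$ and with $(Q,\tau)=(\psi_1-L-1,L)$. Since $(t-1)L=k+L(t-\theta)$, we get
\begin{equation}\label{lower}
\varphi_t\geq\psi_1+k+L\max\{t-\theta,0\}-C.
\end{equation}
We claim that
\begin{equation}\label{upper}
\varphi_{\theta(z)}(z)\leq\psi_1(z)+k(z)+C.
\end{equation}
Where $\theta=0$ or $\theta=1$, this follows from \eqref{near} and \eqref{n1}. Any other point lies in the region $\{\varepsilon<q<1\}$, on an analytic curve $Z=G^{-1}(\bfC e)$ with $|e|=1$. On $Z$ we have $q=|\langle G,e\rangle|^2$. So on this part of $Z$ the functions $k$ and $\theta$ are locally real parts of holomorphic functions. By \eqref{hcma} and \eqref{n1}, the function $\varphi-\psi_1+A|z|^2$ is plurisubharmonic in $(z,w)$. Therefore
\[ \varphi_{\theta(z)}(z)-\psi_1(z)+A|z|^2-k(z) \]
is subharmonic on $Z\cap\{\varepsilon<q<1\}$. It is at most $C$ on the boundary, and \eqref{upper} follows from the maximum principle.

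By convexity, $\dot\varphi_t$ is at least $(\varphi_t-\varphi_\theta)/(t-\theta)$ for $t>\theta$, and at most this quotient for $t<\theta$. The lemma now follows from \eqref{lower} and \eqref{upper}.
\end{proof}

\section{Estimates for nondegenerate geodesics}\label{N}

In this section $\omega$ is K\"ahler and $\varphi$ is a weak geodesic. Locally we write $\Theta=\omega+dd^c\varphi=dd^c\Phi$ with $\Phi$ independent of $s$. We put $z_0=w$; the indices $a,b$ run from $0$ to $n$, and $j,l$ from $1$ to $n$.

Let $T^{a\bar b}$ be the cofactor matrix of $\Phi_{a\bar b}$, which represents the closed current $\Theta^n$. It is bounded, and
\[ \partial_aT^{a\bar b}=\partial_{\bar b}T^{a\bar b}=0 \]
in the sense of distributions. The function $\dot\varphi$ is Lipschitz, since $\partial_a\dot\varphi=2\Phi_{a\bar0}$. Also $T^{a\bar b}\partial_a\dot\varphi=0$, since $\det\Phi_{a\bar b}=0$. Hence for any smooth function $\chi\geq0$ on $\mathbb R$ the matrix
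\[ S^{a\bar b}=\chi(\dot\varphi)\,T^{a\bar b} \]
is again divergence free. Its entry $S^{0\bar0}$ is the density of the measure
\[ \mu_t=\chi(\dot\varphi_t)\,\omega_{\varphi_t}^n/n! \]
on $M$, which is weakly continuous in $t\in[0,1]$. Since $\partial_aS^{a\bar0}=0$, the mass of $\mu_t$ is constant, as observed by Berndtsson~\cite{Be}.

For $f\in W^{1,2}_{loc}(M\times(0,1))$ let
\[ \cL f=\partial_{\bar b}(S^{a\bar b}\partial_af)=\partial_a\partial_{\bar b}(S^{a\bar b}f). \]
Up to a constant factor this is the current $dd^c(f\chi(\dot\varphi)\Theta^n)$, so it is globally defined. If $f\in W^{2,2}_{loc}$ then $\cL f=S^{a\bar b}f_{a\bar b}$. Testing against functions of $t$ gives
\begin{equation}\label{second}
\frac{d^2}{dt^2}\int_Mf\,d\mu_t=4\int_M\cL f
\end{equation}
as distributions on $(0,1)$.

For the rest of the section assume that $\varphi$ is nondegenerate. Then the kernel of $\Theta$ is spanned almost everywhere by $\xi=\partial_w+V$, where $V=V^j\partial_j$ is a bounded section of $T^{1,0}M$, and
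\[ T^{a\bar b}=\det(\Phi_{j\bar l})\,\xi^a\overline{\xi^b}. \]
For smooth solutions $V$ is holomorphic along the Monge-Amp\`ere foliation~\cite{BK}. The next lemma is a weak form of this fact. A related use of $\bar\partial V$ for nondegenerate geodesics appears in \cite{Ber}.

\begin{lemma}\label{sob}
$V\in W^{1,2}_{loc}$, and $T^{a\bar b}\partial_{\bar b}V^j=0$ almost everywhere.
\end{lemma}

\begin{proof}
We work in a chart and denote translation by a small vector $h\in\bfC^{n+1}$ by a subscript. Let $u=\Phi_h-\Phi$ and $P=\sum_{m=0}^{n-1}\Theta^m\wedge\Theta_h^{n-1-m}$. Since $\Theta^{n+1}=\Theta_h^{n+1}=0$,
\[ \Theta_h\wedge\Theta^n+\Theta\wedge\Theta_h^n=-(\Theta_h-\Theta)\wedge(\Theta_h^n-\Theta^n)=-(dd^cu)^2\wedge P. \]
Now $P$ is closed and bounded, and $dd^c(du\wedge d^cu)=-(dd^cu)^2$. So for any cutoff function $\eta\geq0$,
\[ \int\eta\,(\Theta_h\wedge\Theta^n+\Theta\wedge\Theta_h^n)=\int dd^c\eta\wedge du\wedge d^cu\wedge P=O(|h|^2). \]
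The integration by parts is justified by mollifying $\Phi$, which lies in $W^{2,p}_{loc}$ for all $p$. The last bound holds because $\|du\|_{L^2}=O(|h|)$.

Both terms on the left are nonnegative. The density of the first is a constant multiple of $\det(\Phi_{j\bar l})(\Phi_h)_{a\bar b}\xi^a\overline{\xi^b}$. Since $\Theta_h$ annihilates $\xi_h$, we may replace $\xi$ here by $\xi-\xi_h=V-V_h$. By nondegeneracy the density is at least a positive constant times $|V-V_h|^2$. Hence $\int\eta|V-V_h|^2=O(|h|^2)$, and $V\in W^{1,2}_{loc}$.

Finally $T^{j\bar b}=V^jT^{0\bar b}$. Taking the divergence in $\bar b$ gives $T^{0\bar b}\partial_{\bar b}V^j=0$, and it remains to note that $T^{a\bar b}=\xi^aT^{0\bar b}$.
\end{proof}

The bound just obtained depends on $c_0$. The following identity does not.

\begin{proposition}\label{chain}
Let $\Psi(w,z,v)$ be a smooth function on the product of the strip $\{0<t<1\}$ with $T^{1,0}M$, independent of $s$. Let $X=(w,z,V)$, with components $X^I$ in local holomorphic coordinates. Then
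\[ \frac{d^2}{dt^2}\int_M\Psi(X)\,d\mu_t=4\int_M\Psi_{I\bar J}(X)\,(\xi X^I)\,\overline{\xi X^J}\,d\mu_t\in L^1_{loc}(0,1). \]
\end{proposition}

\begin{proof}
Each component $f=X^I$ is locally in $W^{1,2}\cap L^\infty$ and satisfies $S^{a\bar b}\partial_{\bar b}f=0$. Hence $S^{a\bar b}\partial_a\bar f=0$, and
\[ \partial_{\bar b}(S^{a\bar b}\partial_af)=\partial_a\partial_{\bar b}(S^{a\bar b}f)=\partial_a(S^{a\bar b}\partial_{\bar b}f)=0. \]
By the chain rule, $S^{a\bar b}\partial_a\Psi(X)=\Psi_I(X)\,S^{a\bar b}\partial_aX^I$. Each term on the right is the product of a $W^{1,2}$ function and a divergence free $L^2$ field. The product rule therefore applies and gives
\[ \cL\,\Psi(X)=\Psi_{I\bar J}(X)\,S^{a\bar b}\,\partial_aX^I\,\overline{\partial_bX^J}. \]
We conclude by \eqref{second}.
\end{proof}

In particular $\int\Psi(X)\,d\mu_t$ agrees almost everywhere with a $C^1$ function of $t$. We shall always use this representative.

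\section{Generic degeneration}\label{G}

Let $\cU$ be the complement in $\cH\times\cH$ of the $d_1$ closure of the set of pairs with nondegenerate geodesics. By the last paragraph of Section~\ref{P}, Theorem~\ref{th1} is a consequence of the following.

\begin{proposition}\label{main}
Let $r=e^{-Y}$. If $Y$ is sufficiently large and then $\varepsilon$ is sufficiently small, both depending only on $n$ and $A$, then $(\psi_0+g,\psi_1)\in\cU$.
\end{proposition}

Let $\varphi$ be the weak geodesic from $\psi_0+g$ to $\psi_1$. Suppose, to the contrary, that there are nondegenerate geodesics $\varphi^m$ whose endpoints converge to those of $\varphi$ in $d_1$. Choose a smooth $\chi\geq0$ which is positive exactly on $(L/4,3L/4)$, and let $\mu_t$ and $\mu_t^m$ be the corresponding measures.

We first check that $\mu_t\neq0$. Let $\tau=\max(\varphi_1-\varphi_0)\geq L-C$. Lemma~\ref{comp} with $Q=\psi_1-\tau$ shows that $\dot\varphi_0\geq\tau$ where this maximum is attained. On the other hand, $\dot\varphi_0\leq\varphi_1-\varphi_0\leq0$ outside the support of $g$. So the continuous function $\dot\varphi_0$ takes the value $L/2$, and $\mu_0\neq0$. We multiply $\chi$ by a constant so that every $\mu_t$ has mass one.

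\begin{lemma}\label{conv}
For $0<t<1$ we have $\mu_t^m\to\mu_t$ weakly, and
\[ \int_M(\varphi_t^m-\psi_1)\,d\mu_t^m\to\int_M(\varphi_t-\psi_1)\,d\mu_t, \]
with a bound which is uniform in $t$.
\end{lemma}

\begin{proof}
By Hartogs' lemma at the endpoints and the comparison principle, there are $\varepsilon_m\to0$ such that $D_t^m:=\varphi_t+\varepsilon_m-\varphi_t^m\geq0$ for all $t$. Since $E$ is affine along both geodesics,
\[ d_1(\varphi_t^m,\varphi_t+\varepsilon_m)=E(\varphi_t+\varepsilon_m)-E(\varphi_t^m)\to0 \]
uniformly in $t$. Hence $\omega^n_{\varphi_t^m}\to\omega^n_{\varphi_t}$ weakly, and by \eqref{energy}, $\int D_t^m\,\omega^n_{\varphi_t^m}\to0$ uniformly in $t$. For small $h>0$, convexity gives
\[ \frac{\varphi_t-\varphi_{t-h}-D_t^m}h\leq\dot\varphi_t^m\leq\frac{\varphi_{t+h}-\varphi_t+D_t^m}h. \]
Let $m\to\infty$ and then $h\to0$. As $\varphi$ is $C^1$, we obtain $\int|\dot\varphi_t^m-\dot\varphi_t|\,\omega^n_{\varphi_t^m}\to0$. Both assertions follow, because $\chi$ is Lipschitz and $\varphi_t$, $\dot\varphi_t$ are continuous.
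\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
We use the time variable
\[ y=\frac Lc(t-1)-4\log r,\qquad|y|\leq Y+2, \]
and denote derivatives in $y$ by primes. For small $\varepsilon$ this interval lies in $\{0<t<1\}$. Let $V$ be the vector field associated with $\varphi^m$ in Section~\ref{N}, and put
\[ \Xi=\frac{2c}L\,\xi,\qquad U=\frac{2c}L\,V,\qquad N_m(y)=\int_M|U|^2\,d\mu_y^m. \]
In Proposition~\ref{chain} we may then replace $t$ by $y$ and $\xi$ by $\Xi$, and drop the factor $4$.

\medskip
{\em Step 1. The supports of the limit measures.} By Lemma~\ref{loc}, $|t-\theta|\leq C/L$ on the support of $\mu_t$. For large $Y$ and small $\varepsilon$ this forces $\varepsilon<q<1$ and
\[ |\log(q/r^4)-y|\leq C\quad\mbox{on } \operatorname{supp}\mu_y. \]
We combine this with \eqref{qsize} and the inequality $|z_j^2-r^2|\geq r\min_\pm|z_j\pm r|$. We find constants $R$ and $K$, depending only on $n$ and $A$, with the following properties.
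\begin{enumerate}
\item[(a)] $\operatorname{supp}\mu_y\subset\{|z|\leq Rr\max(1,e^{y/4})\}$.
\item[(b)] For $y\leq-K$, $\operatorname{supp}\mu_y$ is within distance $Cre^{y/2}\leq r/4$ of the wells.
\item[(c)] For $y=K$, $\operatorname{supp}\mu_y\subset\{|z|>2Rr\}$.
\end{enumerate}
We take $Y\geq K+1$.

\medskip
{\em Step 2. Upper bounds for the speed.} Since $T^{a\bar b}\Phi_{a\bar b}=0$ and $\gamma\leq\omega_{\psi_1}$, formula~\eqref{second} gives
\[ N_m\leq-\Big(\int_M(\varphi^m-\psi_1)\,d\mu_y^m\Big)''. \]
Let $\eta(y)\geq0$ be a test function supported in an interval $I$. Let $f\in C^\infty(M)$ satisfy $dd^cf=\omega_{\psi_1}$ near the supports of $\mu_y$ for $y\in I$. For the limit geodesic we then have $\cL(\varphi-\psi_1+f)=0$ over $I$, so $\int(\varphi-\psi_1+f)\,d\mu_y$ is affine on $I$. By Lemma~\ref{conv},
\[ \limsup_{m\to\infty}\int\eta N_m\,dy\leq\int\eta''(y)\int_Mf\,d\mu_y\,dy. \]

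We use this twice, with $\int|\eta''|\leq C$. For $I=[-Y-2,Y+2]$ we take $f=\rho$ near $p$. By (a), $|f|\leq Cr^2e^{Y/2}$ on the supports. For $I=[-Y-2,-Y+1]$ we take $f$, on the ball of radius $r/2$ about each well, to be $\rho$ minus its first order Taylor polynomial at that well. By (b), $|f|\leq Cr^2e^{-Y}$ on the supports. Thus for large $m$,
\begin{equation}\label{speed}
\int_{-Y-1}^{Y+1}N_m\,dy\leq Cr^2e^{Y/2},\qquad\int_{-Y-1}^{-Y}N_m\,dy\leq Cr^2e^{-Y}.
\end{equation}

\medskip
{\em Step 3. A three lines argument.} Set
\[ \kappa=r^{-2}e^{Y/8-3y/4}\,|U|^2,\qquad\Lambda_m(y)=\int_M\log(1+\kappa)\,d\mu_y^m. \]
By \eqref{speed}, the integrals of $\Lambda_m$ over $[-Y-1,-Y]$ and over $[Y,Y+1]$ are both at most $Ce^{-Y/8}$. The function $\log(1+\kappa)$ is convex in $\log\kappa$, with derivative between $0$ and $1$. So \eqref{curv} and Proposition~\ref{chain} give $\Lambda_m''\geq-N_m$. Using \eqref{speed} again and $r=e^{-Y}$, we obtain
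\begin{equation}\label{small}
\Lambda_m\leq Ce^{-Y/8}+CYr^2e^{Y/2}\leq Ce^{-Y/8}\quad\mbox{on } [-Y,Y].
\end{equation}

\medskip
{\em Step 4. The mass cannot leave the wells.} Let $F(z)=F_0(z/r)$, where $F_0$ is a fixed cutoff function equal to $1$ on $\{|z|\leq R\}$ and supported in $\{|z|\leq2R\}$. Fix a smooth function $\lambda$ with $\lambda(0)=1$ and $\lambda=0$ on $[1,\infty)$. We apply Proposition~\ref{chain} to
\[ \Psi=F(z)\lambda(\kappa)+B\log(1+\kappa), \]
where $B$ is a constant to be chosen.

Near the support of $F$ the metric $\gamma$ is Euclidean. There $\kappa=|\hat U|^2$, where $\hat U$ is $U$ multiplied by the exponential of an affine holomorphic function of $w$. Let $W=\Xi\hat U$. In the direction $\Xi X$, the complex Hessian of $\log(1+\kappa)$ is at least $|W|^2/(1+\kappa)^2$. That of $F\lambda(\kappa)$ vanishes where $\kappa\geq1$, and is at least $-C(r^{-2}|U|^2+|W|^2)$ where $\kappa\leq1$. We fix $B\leq C$ large enough to absorb the term $|W|^2$. Note that $r^{-2}|U|^2\leq Ce^{-Y/8}$ when $\kappa\leq1$ and $|y|\leq K$. Away from the support of $F$ we use \eqref{curv} as in Step~3.

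For large $m$ the mass of $\mu_y^m$ is at most $2$. It follows that $H_m(y)=\int\Psi\,d\mu_y^m$ satisfies
\[ H_m''\geq-Ce^{-Y/8}-CN_m\quad\mbox{on } [-K,K]. \]
By \eqref{speed}, therefore,
\[ H_m(0)\leq\tfrac12\big(H_m(-K)+H_m(K)\big)+Ce^{-Y/8}. \]
Since $|\Psi-F|\leq C\log(1+\kappa)$, estimate~\eqref{small} allows us to replace $H_m(y)$ here by $\int F\,d\mu_y^m$. Now let $m\to\infty$. By (a) and (c), $\int F\,d\mu_y$ equals $1$ at $y=-K$ and $y=0$, and it equals $0$ at $y=K$. Hence
\[ 1\leq\tfrac12+Ce^{-Y/8}, \]
which is false for large $Y$. This proves the proposition and Theorem~\ref{th1}.
\end{proof}

\section{Vanishing on open sets}\label{V}

In this section we prove Theorem~\ref{th2}. Let $\mathbb D^n$ be the unit polydisc, $\mathbb T^n$ its distinguished boundary, and $\sigma=z_1\cdots z_n$. We cover the unit circle by the two closed arcs
\[ I_0=\{|\sigma|=1,\ \mathrm{Im}\,\sigma\leq\tfrac12\},\qquad I_1=\{|\sigma|=1,\ \mathrm{Im}\,\sigma\geq-\tfrac12\}, \]
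and put $\Gamma_i=\{z\in\mathbb T^n:\sigma\in I_i\}$.

\begin{lemma}\label{zero}
For $i=0,1$ there is a smooth strictly plurisubharmonic function $h_i\geq0$ on $\bfC^n$ which vanishes on $\Gamma_i$.
\end{lemma}

\begin{proof}
By Runge's theorem there is a polynomial $p_i$ with $|p_i|\leq1$ on $I_i$ and $|p_i|\geq2$ on $\{|\sigma|\leq\frac12\}$. Let $k_i=\lambda(|p_i(\sigma)|^2+|\sigma|^2)$, where $\lambda$ is smooth and convex, $\lambda=0$ on $(-\infty,2]$, and $\lambda'>0$ on $(2,\infty)$. Then $k_i\geq0$ is subharmonic and vanishes on $I_i$. On $\{|\sigma|\leq\frac12\}$ it is positive and strictly subharmonic.

Let $\ell\in C^\infty(\bfC)$ equal $\log|\sigma|^2$ for $|\sigma|\geq\frac12$. For large $B$, the function $Bk_i-\ell$ is subharmonic on $\bfC$ and at least $n$ on $\{|\sigma|\leq\frac12\}$. Set
\[ h_i=|z|^2-n+Bk_i(\sigma)-\ell(\sigma). \]
This function is strictly plurisubharmonic, and it is nonnegative where $|\sigma|\leq\frac12$. Elsewhere it equals $\sum_j(|z_j|^2-1-\log|z_j|^2)+Bk_i(\sigma)$, which is nonnegative and vanishes on $\Gamma_i$.
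\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $\varrho=\rho-\psi_1$, so that $\omega=dd^c\varrho$ in the coordinate ball. By \eqref{n1} and \eqref{n2},
\[ |z|^2\leq\varrho+\psi_1\leq\varrho+\psi_0\leq2A|z|^2. \]
Put $a=2An+2$ and $\Omega=\{|z|^2<a+3\}$. Choose $b>0$ with $bh_i\leq1$ on $\Omega$. Let $\widetilde\max$ be a regularized maximum which is at least the maximum, and equals it when the arguments differ by at least $1$. Define
\[ \varphi_i=\widetilde\max\{a+bh_i,\ \varrho+\psi_i\}-\varrho,\qquad Q=\max\{a,\ \varrho+\psi_1\}-\varrho\quad\mbox{in }\Omega. \]
Near $\partial\Omega$ these functions equal $\psi_i$ and $\psi_1$, respectively, and we extend them accordingly to $M$. Then $\varphi_i\in\cH$, and $\varphi_i-\psi_i$ is bounded in $C^2$ independently of $\delta$.

Let $\varphi$ be the weak geodesic joining $\varphi_0$ and $\varphi_1$. The function $Q$ is $\omega$-plurisubharmonic and lies below both endpoints, so $\varphi_t\geq Q$ by Lemma~\ref{comp}. On the closed polydisc, the function $u(z,t)=\varphi_t+\varrho-a$ therefore satisfies
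\[ u\geq0,\qquad u(\cdot,0)=bh_0,\qquad u(\cdot,1)=bh_1. \]
It is plurisubharmonic in $(z,w)$. By convexity in $t$ it vanishes on $(\Gamma_0\cap\Gamma_1)\times[0,1]$.

Let $\vartheta$ be a continuous function from the unit circle to $[0,1]$, equal to $0$ outside $I_1$ and to $1$ outside $I_0$. Extend it harmonically to the disc. The function $u(z,\vartheta(\sigma))$ is plurisubharmonic in $\mathbb D^n$, continuous on the closure, and zero on $\mathbb T^n$. Since it is nonnegative, it vanishes identically.

Choose two such functions with $\vartheta^-(1)=0$ and $\vartheta^+(1)=1$. By convexity, $u(\cdot,t)=0$ on the open set
\[ \{z\in\mathbb D^n:\ \vartheta^-(\sigma)<t<\vartheta^+(\sigma)\}. \]
For $0<t<1$ this set contains all points of $\mathbb D^n$ close to $(1,\dots,1)$, and on it $\omega_{\varphi_t}=dd^cu(\cdot,t)=0$.
\end{proof}

\section{The Hermitian case}\label{H}

When $\omega$ is not closed, neither is $\Theta^n$, and Section~\ref{N} does not apply. We use instead that a classical geodesic transports the level sets of $\dot\varphi$. This is also the starting point of \cite{Da14}.

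\begin{proof}[Proof of Theorem~\ref{th3}]
Condition \eqref{near} is open in $C^0$. So it suffices to show that no classical geodesic $\varphi$ satisfies it when $r$, and then $\varepsilon$, are small. Suppose that one does. Let $\Omega=\{|z|\leq2\sqrt n\,r\}$, and write $C_r$ for constants which may also depend on $r$, but not on $\varepsilon$. Note that $L\to\infty$ as $\varepsilon\to0$.

On $\Omega$ we have $q\leq Cr^4$, so $L(1-\theta)\geq c\log(1/(Cr^4))$. By Lemma~\ref{loc} we can fix $r$ so small that
\begin{equation}\label{h1}
\dot\varphi_1>L/2\quad\mbox{on }\Omega.
\end{equation}

Next, $q\geq r^4$ in the coordinate ball outside $\Omega$, and also on $\{\mathrm{Re}\,z_1=0\}$. At these points, and outside the coordinate ball, we get
\[ \dot\varphi_0\leq\varphi_1-\varphi_0\leq2-g\leq C_r. \]
Hence for small $\varepsilon$,
\begin{equation}\label{h2}
\{\dot\varphi_0>L/4\}\subset\Omega\cap\{\mathrm{Re}\,z_1\neq0\}.
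\end{equation}

We claim that there are points $z^\pm\in\Omega$ with
\begin{equation}\label{h3}
\pm\mathrm{Re}\,z_1^\pm>0,\qquad\dot\varphi_0(z^\pm)>L/2.
\end{equation}
Let
\[ \tilde q=|z_1+r|^2+\sum_{j\geq2}|z_j^2-r^2|^2,\qquad\tilde g=c\,\zeta\log(\tilde q+\varepsilon). \]
As for $g$, we may assume that $c$ was chosen so that $dd^c\tilde g\geq-\beta$, and we have $\tilde g\leq0$. Thus $Q=\psi_1+\frac13(g+\tilde g)$ belongs to $\cH$, and $\varphi_0-Q$ differs by less than $1$ from
\[ \psi_0-\psi_1+\tfrac13(2g-\tilde g). \]
At $(r,\dots,r)$ this expression is at most $-2L/3+C_r$. Outside $\Omega$ it is at least $-C_r$. On $\Omega\cap\{\mathrm{Re}\,z_1\leq0\}$ we have $q\geq r^2\tilde q$, so $g\geq\tilde g-C_r$ and the expression is at least $-L/3-C_r$.

For small $\varepsilon$, therefore, the minimum $-\tau$ of $\varphi_0-Q$ satisfies $\tau\geq2L/3-C_r$ and is attained at a point $z^+\in\Omega$ with $\mathrm{Re}\,z_1^+>0$. Since $Q\leq\psi_1\leq\varphi_1+1$, Lemma~\ref{comp} gives
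\[ \varphi_t\geq Q-\tau+t(\tau-1), \]
with equality at $(z^+,0)$. Thus $\dot\varphi_0(z^+)\geq\tau-1>L/2$. The point $z^-$ is found in the same way, and \eqref{h3} is proved.

By \eqref{geo}, the continuous vector field
\[ \partial_t-\mathrm{Re}\big(g(\varphi)^{j\bar k}\dot\varphi_{\bar k}\,\partial_j\big) \]
annihilates the $C^1$ function $\dot\varphi$. Approximate it uniformly by a smooth field $\partial_t+Z_t$, with $Z_t$ tangent to $M$, such that $|(\partial_t+Z_t)\dot\varphi|\leq1$. Following the flow lines back to $t=0$ defines a continuous retraction of $M\times[0,1]$ onto $M\times\{0\}$ which changes $\dot\varphi$ by at most $1$.

Consider the path which rises from $(z^+,0)$ to $(z^+,1)$, crosses $\Omega\times\{1\}$ to $(z^-,1)$, and descends to $(z^-,0)$. By \eqref{h1}, \eqref{h3} and convexity in $t$, we have $\dot\varphi>L/2$ along it. Its image under the retraction joins $z^+$ to $z^-$ inside $\{\dot\varphi_0>L/2-1\}$. For $L>4$ this contradicts \eqref{h2}.
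\end{proof}

\end{document}
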